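\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\dH}{d_{\Hy}}
\newcommand{\eps}{\varepsilon}
\newcommand{\core}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Anchored expansion and rigidity of clusters]{Anchored expansion, rigidity, and quasi-isometries of percolation clusters in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a Cayley graph of a cocompact lattice in hyperbolic space of dimension $d\geq3$, the infinite clusters of two independent bond percolations with parameters close to $1$ are almost surely not quasi-isometric. This gives a negative answer to a question of Ab\'ert. We also show that, of two independent Poisson processes in the same space, neither embeds quasi-isometrically in the other, whatever their intensities. In both models, a quasi-isometry of one sample to itself fixes every point at infinity.
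\end{abstract}

\maketitle

\section{Introduction}

A map $f\colon Y\to Y'$ of metric spaces is a \emph{$K$-quasi-isometric embedding} if
\[
 K^{-1}d_Y(x,y)-K\leq d_{Y'}(f(x),f(y))\leq Kd_Y(x,y)+K
\]
for all $x,y\in Y$. It is a \emph{$K$-quasi-isometry} if, in addition, every point of $Y'$ is within distance $K$ of $f(Y)$. In \emph{Bernoulli bond percolation} on a graph, each edge is open with probability $p$ and closed otherwise, independently. The components of the open subgraph are called \emph{clusters}, and each is a metric space under its own graph metric.

Ab\'ert asked whether two infinite clusters of independent percolations on a Cayley graph of a finitely generated group are quasi-isometric; see the introduction of~\cite{Peled} for the history. The two clusters contain the same finite patterns with the same frequencies, and $K$ is allowed to be as large as one likes. So any obstruction has to come from the way the rare patterns are arranged in space.

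We will show that there is such an obstruction for lattices in the hyperbolic space $\Hy^d$, $d\geq3$. We identify the vertices of a Cayley graph of a lattice with one of its free orbits in $\Hy^d$. When $p$ is close to $1$, there is exactly one infinite cluster~\cite{BB}.

\begin{theorem}\label{thm:cluster}
Let $d\geq3$, and let $G$ be a Cayley graph of a cocompact lattice in $\operatorname{Isom}(\Hy^d)$. There is $p_0<1$ with the following property. Let $Y$ and $Y'$ be the infinite clusters of independent bond percolations on $G$ with parameters $p,p'\in(p_0,1)$. Then almost surely:
\begin{enumerate}
\item there is no quasi-isometry from $Y$ to $Y'$;
\item every quasi-isometry from $Y$ to itself extends continuously to the identity map of the sphere at infinity.
\end{enumerate}
\end{theorem}

\subsection*{Random subsets and Poisson processes}

Szegedy and, independently, Benjamini proposed a version of the question in which connectivity plays no role~\cite{Peled}. One keeps each vertex with probability $p$, or takes a Poisson process, and gives the resulting set the metric of the ambient space. Here we need no assumption on the density, and we can exclude embeddings as well.

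\begin{theorem}\label{thm:subset}
Let $d\geq3$. Let $Y$ and $Y'$ be independent Poisson processes in $\Hy^d$ with positive constant intensities, or independent Bernoulli subsets of the vertices of a graph $G$ as above with parameters $p,p'\in(0,1)$. Give both sets the ambient metric. Then almost surely:
\begin{enumerate}
\item there is no quasi-isometric embedding of $Y$ in $Y'$;
\item every quasi-isometric embedding of $Y$ in itself extends continuously to the identity map of the sphere at infinity.
\end{enumerate}
\end{theorem}

Thus even a very sparse Poisson process does not embed in a very dense one.

\subsection*{Discussion}

Earlier work has concentrated on the second version of the question. Peled~\cite{Peled} obtained quantitative results on the line, and Basu and Sly~\cite{BasuSly} proved that two independent Bernoulli subsets of $\Z$ are quasi-isometric. Basu, Sidoravicius and Sly~\cite{BSS} extended the related Lipschitz embedding theorem of~\cite{BasuSly} to higher dimensional lattices. The closest result to ours is due to Li, Yu and Zheng~\cite{LYZ}, who showed that independent random subsets of a product of two regular trees are not quasi-isometric.

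That result rests on higher rank rigidity, under which the ambient space already has few quasi-isometries. By contrast, every quasiconformal map of the sphere is induced by a quasi-isometry of $\Hy^d$, so the rigidity in our theorems is created by the randomness. To our knowledge, Theorem~\ref{thm:subset} is the first result of this kind in rank one, and Theorem~\ref{thm:cluster} is the first for clusters with their own metric.

A cluster contains arbitrarily bad finite pieces, so hyperbolic geometry cannot be applied to it uniformly. We deal with this by the method that Benjamini, Paquette and Pfeffer~\cite{BPP} used for the hyperbolic Poisson Voronoi tessellation. They replace a uniform isoperimetric inequality by an \emph{anchored} one, proved by a union bound over connected sets through the root. They then confine the defects to Vir\'ag's isolated cores~\cite{Virag}, and show that random walk avoids the defects for a positive fraction of the time. Each step has a counterpart here. Lemma~\ref{lem:excess} is the anchored bound; for percolation, estimates of this type are standard, see~\cite{ChenPeres}. Lemma~\ref{lem:detour} isolates a core and routes paths around it. Proposition~\ref{prop:ocean} shows that \emph{every} geodesic ray avoids the heavy defects for most of the time.

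The remaining ingredients come from the rigidity theory of lattices. We show that a quasi-isometry induces a boundary map that is absolutely continuous on lines. This is a length--area argument in the tradition of Mostow~\cite{Mostow}, in a discrete form close to that of Bonk and Saksman~\cite{BonkSaksman}. We then magnify near a point of differentiability, as Schwartz~\cite{Schwartz} did to compare patterns of horoballs. Near such a point, the position of the image is determined at all small scales by finitely many real parameters. That is too little freedom to match two independent random patterns.

\subsection*{Open questions}

We say nothing about the hyperbolic plane. Its boundary maps can be singular, and we expect the opposite answer.

\begin{conjecture}
Two independent Poisson processes in $\Hy^2$ are almost surely quasi-isometric.
\end{conjecture}

Our proof of Theorem~\ref{thm:cluster} uses that $p$ is close to $1$. It would be good to know whether the theorem holds whenever the infinite cluster is unique and $p<1$, and whether it holds for embeddings. We would also expect both theorems to extend to the other rank one symmetric spaces.

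\section{Rigidity}\label{sec:rigidity}

In this section we state three propositions and deduce both theorems from them.

Put $n=d-1\geq2$. We use the model $\Hy=\R^n\times(0,\infty)$, with boundary $\partial\Hy=\R^n\cup\{\infty\}$, metric $\dH$ and balls $B(z,r)$. The first basis vector of $\R^n$ is $\mathbf e$. Let $V\subset\Hy$ be the vertex set of $G$, fix $o\in V$, and write $|z|=\dH(o,z)$ for $z\in\Hy$. Let $[z]$ be the vertex nearest to $z$, with ties broken by a fixed enumeration. The metrics $d_G$ and $\dH$ are bi-Lipschitz equivalent on $V$, and $B(z,r)$ contains at most $Ce^{nr}$ vertices.

The Poisson case of Theorem~\ref{thm:subset} follows from the Bernoulli case. Indeed, $\Hy$ admits a torsion-free cocompact lattice~\cite{Borel}. The translates of a Dirichlet domain that contain a Poisson point form a Bernoulli subset of the lattice, at finite Hausdorff distance from the process.

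We therefore have two settings. In the \emph{cluster setting}, $Y$ and $Y'$ are as in Theorem~\ref{thm:cluster}. In the \emph{subset setting}, they are Bernoulli subsets of $V$ with the metric $\dH$. In each setting we allow two cases: the configurations are independent, or there is only \emph{one sample} and $Y'=Y$. The letter $C$ denotes constants that depend only on $G$ and, in the subset setting, on $p$. Constants $C_K$ may also depend on $K$, which we take to be an integer. In the cluster setting we increase $p_0$ finitely many times.

\subsection{The excess}

The lattice is nonamenable and finitely presented. So there are $\iota>0$ and an integer $g$ such that:
\begin{itemize}
\item every finite $S\subset V$ has at least $\iota|S|$ boundary edges;
\item every cycle of $G$ is a sum, modulo $2$, of closed walks of length at most $g$.
\end{itemize}
We call these closed walks \emph{short loops}. Let $\kappa$ bound the number of vertices that lie on short loops through a given edge, and put
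\[
 \eps=\min\Big\{\frac\iota4,\ \frac1{4\kappa},\ \frac1{4g+8}\Big\}.
\]
In the cluster setting, let $c(S)$ be the number of closed edges with an endpoint in $S$. The \emph{excess} at $x\in V$ is
\[
 X(x)=\max\Big\{0,\ \sup_{S}\big(c(S)-\eps|S|\big)\Big\},
\]
where $S$ runs over finite $G$-connected sets containing $x$. Thus each such $S$ has at least $(\iota-\eps)|S|-X(x)$ open boundary edges, which is an anchored expansion inequality. Adding a path to $S$ shows that
\begin{equation}\label{eq:lip}
 X(y)\leq X(x)+\eps\, d_G(x,y).
\end{equation}
We put $X(z)=X([z])$ for $z\in\Hy$, and we write $c'$ and $X'$ for the same quantities in the configuration of $Y'$. Lemma~\ref{lem:excess} will show that
\begin{equation}\label{eq:tail}
 \Pr[X(x)>s]\leq(1-p)^s\qquad(s\geq0).
\end{equation}

\begin{proposition}\label{prop:ocean}
In the cluster setting there is a constant $L_0$ such that the following holds almost surely. For every $\xi\in\R^n$, every $L\geq L_0$ and all sufficiently large $N$,
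\[
 \#\{1\leq k\leq N: X(\xi,L^{-k})>\log L\}\leq N/10 .
\]
\end{proposition}

\subsection{Tripods}

Fix $b\geq10$. The \emph{children} of $(x,t)\in\Hy$ are the three points $(x+it\mathbf e,t/b)$ with $i\in\{-1,0,1\}$. The descendants of a point $z$ form a ternary tree $\mathbb T(z)$. By the distance formula in $\Hy$, the distance between two of its vertices is $\log b$ times their tree distance, up to a bounded error. Distinct vertices are at distance at least $\log b$.

In the cluster setting, take $b=10$. Call $w\in\mathbb T(z)$ \emph{good} if three fixed $G$-geodesics, from $[w]$ to the vertices nearest its three children, are open, and put $y(w)=[w]$. In the subset setting, call $w$ good if $B(w,\frac13\log b)$ contains a point of $Y$, and let $y(w)$ be such a point.

There is a \emph{tripod} at $z$ if $z$ is good and each of its children is the root of an infinite binary subtree of good vertices. This event depends only on the configuration within distance $C$ of $\mathbb T(z)$.

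\begin{lemma}\label{lem:tripod}
For a suitable choice of $p_0$ in the cluster setting, or of $b$ in the subset setting, there is a tripod at $z$ with probability at least $1/2$, for every $z\in\Hy$.
\end{lemma}

\begin{proof}
Let $\eta$ bound the probability that a vertex is not good. We can make $\eta$ as small as we like. The states of the vertices have a dependency graph with degrees less than some $D$ that depends only on $G$; in the subset setting they are independent.

Suppose that $w$ is not the root of an infinite good binary subtree. By compactness this fails at a finite depth. Either $w$ is not good, or two of its children fail at a smaller depth. By induction, $w$ is the root of a finite full binary subtree with no good leaf. At most $12^m$ binary subtrees have $m$ leaves, so this has probability at most $\sum_{m\geq1}12^m\eta^{m/D}$, which tends to $0$ with $\eta$.
\end{proof}

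Given a tripod at $z=(x,t)$, choose a ray in each of the three subtrees. These rays converge to the \emph{feet} of the tripod, which have the form
\begin{equation}\label{eq:feet}
 \eta_i=x+(i+\theta_i)t\mathbf e,\qquad|\theta_i|\leq1/9,\quad i\in\{-1,0,1\}.
\end{equation}
The \emph{root} of the tripod is $y(z)\in Y$. Joining two of the rays through $z$ and applying $y(\cdot)$ gives a sequence $(y_s)_{s\in\Z}$ in $Y$, with $y_0$ the root. It runs from one foot to another, and for all $s,s'$ and $m\geq1$,
\begin{equation}\label{eq:legs}
\begin{gathered}
 |s-s'|/C-C\leq d_Y(y_s,y_{s'})\leq C|s-s'|,\\
 |B_Y(y_s,Cm)|\geq2^m/C .
\end{gathered}
\end{equation}
Here $B_Y$ denotes a ball of $Y$. The last bound holds because a good binary subtree hangs from every vertex of the rays.

The \emph{center} of the ideal triangle $(-\mathbf e,\mathbf e,\infty)$ is $(0,\sqrt3)$. Applying isometries defines the center of any three distinct boundary points, and it depends continuously on them. We regard $\partial\Hy$ as the unit sphere in $\R^d$ when we speak of absolute continuity.

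\begin{proposition}\label{prop:boundary}
Almost surely, every quasi-isometric embedding $f\colon Y\to Y'$ extends continuously to a map $\varphi\colon\partial\Hy\to\partial\Hy$. The map $\varphi$ is locally absolutely continuous on almost every line of $\R^n$ parallel to $\mathbf e$.
\end{proposition}

\begin{proposition}\label{prop:center}
Almost surely the following holds for every $K$-quasi-isometric embedding $f\colon Y\to Y'$ and every tripod, with root $y_0$ and feet $\eta_i$. The three points $\varphi(\eta_i)$ are distinct, and their center $\mathsf m$ satisfies
\[
 \dH(f(y_0),\mathsf m)\leq
 \begin{cases}
 C_K&\text{in the subset setting,}\\
 C_K(1+X'(\mathsf m))^{3/5}&\text{in the cluster setting.}
 \end{cases}
\]
\end{proposition}

\subsection{Coincidences}

Let $L$ be a large integer. The \emph{column} of $(x,t)\in\Hy$ is the set $\{(x',t'):|x'-x|<Lt/5\}$. For $\xi\in\R^n$ and $v\in\R^n\setminus\{0\}$, define the \emph{test points}
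\[
 z_{k,j}(\xi,v)=\big(\xi+jL^{1-k}v,\ L^{-k}|v|\big),\qquad k\geq1,\quad1\leq j\leq L/2 .
\]
For fixed $\xi$ and $v$, the columns of these points are pairwise disjoint.

We attach to each $z\in\Hy$ an event $E(z)$ for the configuration of $Y$, and an event $F(z)$ for the configuration of $Y'$. In the subset setting, $E(z)$ is the event that there is a tripod at $z$, and
\[
 F(z)=\{Y'\cap B(z,\log\log\log L)=\emptyset\}.
\]

In the cluster setting, put $\ell=\lceil(\log L)^{4/5}\rceil$. Fix a $G$-geodesic $x_0,x_1,\dots$ from $x_0=[z]$ to a vertex very far above $z$. By the Morse lemma it stays within distance $C$ of the vertical line through $z$. Hence there is a constant $a$ such that no $x_i$ with $i>a$ lies on a path used to define the tripod at $z$. Let $E(z)$ be the event that:
\begin{itemize}
\item there is a tripod at $z$;
\item the path $x_0,\dots,x_{a+\ell}$ is open;
\item all other edges incident to $\mathcal D=\{x_{a+1},\dots,x_{a+\ell}\}$ are closed.
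\end{itemize}
On this event, $\mathcal D$ is a dead end of $Y$, attached at $x_a$. Let $F(z)$ be the event that no connected set $A$ meeting $B(z,(\log L)^{2/3})$ satisfies
\begin{equation}\label{eq:pocket}
 (\log L)^{3/4}\leq|A|\leq(\log L)^{9/10}\quad\text{and}\quad c'(A)\geq2\eps|A| .
\end{equation}

For large $L$, each of these events is determined by the configuration in the column of $z$, and has probability at least $L^{-1/3}$, uniformly in $z$. In the subset setting this follows from Lemma~\ref{lem:tripod} and the bound $\Pr[F(z)]\geq(1-p')^{C(\log\log L)^n}$. In the cluster setting, Harris's inequality gives $\Pr[E(z)]\geq\frac12p^{a+\ell}(1-p)^{C\ell}$, while \eqref{eq:tail} gives
\[
 1-\Pr[F(z)]\leq Ce^{n(\log L)^{2/3}}(1-p')^{\eps(\log L)^{3/4}/2}\longrightarrow0 .
\]

\begin{lemma}\label{lem:coincide}
Fix a sufficiently large $L$, and fix $\xi$ and $v\neq0$. Almost surely the following holds for every $\xi'\in\R^n$, where we require $\xi'\neq\xi$ in the case of one sample. For all large $N$ there is a point $\xi''$ with $|\xi''-\xi'|\leq|v|L^{-2N}/100$, such that for at least $N/2$ values of $k\in(N,2N]$, the event
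\begin{equation}\label{eq:both}
 E(z_{k,j}(\xi,\mathbf e))\cap F(z_{k,j}(\xi'',v))
\end{equation}
occurs for some $j$.
\end{lemma}

\begin{proof}
Let $\Lambda_N$ be a $(|v|L^{-2N}/100)$-dense subset of the set $\{|x|\leq N\}$, with at most $C(v)(NL^{2N})^n$ points. In the case of one sample, use the set $\{|x|\leq N,\ |x-\xi|\geq1/N\}$ instead.

Fix $\xi''\in\Lambda_N$ with $N$ large. All the events $E$ and $F$ appearing in \eqref{eq:both} with $k>N$ are mutually independent. For one sample, this is because the two families of columns lie within horizontal distance $L^{2-N}(1+|v|)$ of $\xi$ and of $\xi''$ respectively. So the scales $k$ fail independently, each with probability at most
\[
 (1-L^{-2/3})^{\lfloor L/2\rfloor}\leq\exp(-L^{1/3}/3).
\]
The probability that more than $N/2$ scales fail for some $\xi''\in\Lambda_N$ is then at most
\[
 C(v)(NL^{2N})^n\,2^N\exp(-NL^{1/3}/6).
\]
For large $L$ this is summable in $N$, and the Borel--Cantelli lemma applies.
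\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cluster} and~\ref{thm:subset} from Propositions~\ref{prop:ocean}, \ref{prop:boundary} and~\ref{prop:center}]
By Fubini's theorem, almost surely the conclusion of Lemma~\ref{lem:coincide} holds for almost every $\xi$, all large integers $L$ and all rational $v\neq0$. By Lemma~\ref{lem:tripod} and independence, almost surely every ball of $\R^n$ contains the three feet of some tripod. Fix configurations with these properties, for which the three propositions also hold.

Let $f\colon Y\to Y'$ be a $K$-quasi-isometric embedding, which in the cluster setting we assume to be a $K$-quasi-isometry. In the case of one sample, assume that $\varphi$ is not the identity. We will reach a contradiction.

\medskip\noindent\emph{Choosing a point of differentiability.}
By Proposition~\ref{prop:center}, every ball of $\R^n$ contains a segment parallel to $\mathbf e$ on which $\varphi$ is not constant. In particular, there is a ball on which $\varphi\neq\infty$ and, in the case of one sample, $\varphi$ has no fixed point. Take such a segment inside this ball. By continuity, $\varphi$ is not constant on any nearby parallel segment. By Proposition~\ref{prop:boundary}, the derivative of $\varphi$ in the direction $\mathbf e$ exists and is nonzero on a subset of the ball of positive measure.

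Choose $\xi$ in this subset for which the conclusion of Lemma~\ref{lem:coincide} holds. With $\xi'=\varphi(\xi)$, we have
\begin{equation}\label{eq:derivative}
 \varphi(\xi+s\mathbf e)=\xi'+sv_*+o(|s|)\quad\text{as }s\to0,
\end{equation}
for some $v_*\neq0$. Now choose $L$ large in terms of $K$ and $v_*$, then a rational $v$ with $|v-v_*|\leq|v_*|L^{-3}$, and finally $N$ large.

\medskip\noindent\emph{Choosing a test point.}
Lemma~\ref{lem:coincide} provides $\xi''$ and at least $N/2$ successful scales $k\in(N,2N]$. In the cluster setting, Proposition~\ref{prop:ocean} shows that $X'(\xi',L^{-k})>\log L$ for at most $N/5$ of them, and we discard these. Take a remaining $k$, and a $j$ for which \eqref{eq:both} occurs. Write
\[
 t=L^{-k},\qquad z=z_{k,j}(\xi,\mathbf e),\qquad z'=z_{k,j}(\xi'',v).
\]
There is a tripod at $z$, with root $y_0$ and feet $\eta_i$. By \eqref{eq:feet} and \eqref{eq:derivative},
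\[
 \big|\varphi(\eta_i)-\xi''-(jL+i)tv\big|\leq t|v|/5,\qquad i\in\{-1,0,1\}.
\]
Up to Euclidean similarities, the triples satisfying these inequalities form a compact family of distinct triples. Hence the center $\mathsf m$ of the points $\varphi(\eta_i)$ satisfies $\dH(\mathsf m,z')\leq C$.

\medskip\noindent\emph{The subset setting.}
Proposition~\ref{prop:center} places the point $f(y_0)\in Y'$ within distance $C_K$ of $z'$. For large $L$ this contradicts $F(z')$.

\medskip\noindent\emph{The cluster setting.}
For large $L$ we have $\dH(z',(\xi',t))\leq5\log L$, so $X'(\mathsf m)\leq C\log L$ by \eqref{eq:lip}. Proposition~\ref{prop:center} gives
\begin{equation}\label{eq:close}
 \dH(f(y_0),z')\leq C_K(\log L)^{3/5}.
\end{equation}
Let $\mathcal D$ be the dead end given by $E(z)$, and let $A=\{y\in Y':d_{Y'}(y,f(\mathcal D))\leq K\}$. Consecutive vertices of $\mathcal D$ have images at distance at most $2K$, so $A$ is connected. Also
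\[
 (\ell-1)/K-K\leq|A|\leq C_K\ell .
\]

Consider an open edge from $y\in A$ to $y'\notin A$. There is $x\in\mathcal D$ with $d_{Y'}(y,f(x))\leq K$. Since $f$ is a quasi-isometry, there is $x'\in Y$ with $d_{Y'}(y',f(x'))\leq K$, and $x'\notin\mathcal D$ because $y'\notin A$. Thus $d_Y(x,x')\leq C_K$. Every open path from $x$ to $x'$ passes through $x_a$, so $y$ is within distance $C_K$ of $f(x_a)$.

It follows that $A$ has at most $C_K$ open boundary edges. For large $L$ we get $c'(A)\geq\iota|A|-C_K\geq2\eps|A|$, so $A$ satisfies \eqref{eq:pocket}. But $A$ contains $f(x_{a+1})$, which is within distance $C_K$ of $f(y_0)$. By \eqref{eq:close}, $A$ meets $B(z',(\log L)^{2/3})$. This contradicts $F(z')$.
\end{proof}

\section{Geometry of the infinite cluster}\label{sec:cluster}

This section contains the proofs of Propositions~\ref{prop:ocean} and~\ref{prop:center}. Until Section~\ref{sec:center} we work in the cluster setting with a single configuration. The results apply equally to $Y$ and to $Y'$.

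\subsection{Probabilistic estimates}

\begin{lemma}\label{lem:excess}
For every $\delta>0$ there is $p(\delta)<1$ such that, for $p>p(\delta)$, $x\in V$ and $s\geq0$,
\[
 \Pr\big[c(S)>\delta|S|+s\text{ for some finite connected }S\ni x\big]\leq(1-p)^s .
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the degree of $G$. At most $(e\Delta)^m$ connected sets of size $m$ contain $x$, and each has at most $\Delta m$ incident edges. So the probability is at most
\[
 \sum_{m\geq1}(e\Delta)^m2^{\Delta m}(1-p)^{\delta m+s}.
\]
Choose $p(\delta)$ so that $e\Delta2^\Delta(1-p(\delta))^\delta\leq1/2$.
\end{proof}

Taking $\delta=\eps$ gives \eqref{eq:tail}. A much smaller $\delta$ gives the estimate along rays.

\begin{proof}[Proof of Proposition~\ref{prop:ocean}]
Put $T=\log L$ and $x_k=[(\xi,L^{-k})]$. There are constants $C_1\geq1$ and $L_0$ such that, for $L\geq L_0$,
\[
 |j-k|T/C_1\leq d_G(x_j,x_k)\leq C_1|j-k|T .
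\]
Let $\delta=\eps/(100C_1^2)$, and assume $p_0\geq p(\delta)$. By Lemma~\ref{lem:excess}, almost surely $c(S)-\delta|S|$ is bounded above over all finite connected $S\ni o$.

Let $I=\{1\leq k\leq N:X(x_k)>T\}$. For $k\in I$, choose a connected $S_k\ni x_k$ with $c(S_k)>\eps|S_k|+T$. Go through these sets in order of decreasing size, and keep a set if it is at graph distance at least $2$ from all sets kept so far. Let $J$ index the sets kept. For each $k\in I$ there is $j\in J$ with $d_G(x_k,x_j)\leq2|S_j|$. Therefore
\begin{equation}\label{eq:vitali}
 |I|\leq\sum_{j\in J}\Big(1+\frac{4C_1|S_j|}{T}\Big)
 \leq\frac{8C_1}{\eps T}\sum_{j\in J}\Big(T+\frac\eps2|S_j|\Big).
\end{equation}

Let $S$ be the union of the sets $S_j$, $j\in J$, with a shortest path that visits $o,x_1,\dots,x_N$ in order. No edge is incident to two of the sets $S_j$, so
\[
 \sum_{j\in J}(\eps|S_j|+T)\leq c(S)\leq\delta\Big(C_1NT+\sum_{j\in J}|S_j|\Big)+O(1),
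\]
where the error does not depend on $N$. As $\delta\leq\eps/2$, the last sum in \eqref{eq:vitali} is at most $\delta C_1NT+O(1)$. Hence $|I|\leq0.08N+O(1)$.
\end{proof}

\subsection{Open paths}

Call two edges \emph{linked} if they lie on a common short loop. For a self-avoiding path $\gamma$ in $G$ with $|\gamma|$ vertices, let $\cB(\gamma)$ be the set of closed edges that can be reached from a closed edge of $\gamma$ by a chain of linked closed edges. Let $S(\gamma)$ consist of the vertices of $\gamma$ and of all short loops through edges of $\cB(\gamma)$. The next lemma follows Antal and Pisztora~\cite{AP}, and its proof uses the cycle space as in Tim\'ar~\cite{Timar}.

\begin{lemma}\label{lem:path}
Almost surely, if $\gamma$ joins two vertices $x,y\in Y$, then $S(\gamma)$ is finite and connected, it contains an open path from $x$ to $y$, and
\begin{equation}\label{eq:size}
 |S(\gamma)|\leq|\gamma|+\kappa\,c(S(\gamma)).
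\end{equation}
Moreover, for all $x,y\in Y$ and $w\in V$,
\begin{equation}\label{eq:chemical}
 d_Y(x,y)\leq C(\dH(x,y)+X(x)),\qquad d_G(w,Y)\leq C(1+X(w)).
\end{equation}
\end{lemma}

\begin{proof}
Build $\cB(\gamma)$ one edge at a time. At each stage, the corresponding vertex set $S$ is connected, contains $x$, and satisfies
\[
 |S|\leq|\gamma|+\kappa c(S)\leq|\gamma|+|S|/4+\kappa X(x).
\]
So the process stops, \eqref{eq:size} holds, and $|S(\gamma)|\leq2|\gamma|+2\kappa X(x)$.

Let $\sigma$ be an open path from $x$ to $y$. Modulo $2$, write $\gamma+\sigma$ as a sum of short loops. Let $\chi_1$ be the sum of those loops that contain an edge of $\cB(\gamma)$, and let $\chi_2$ be the sum of the others. Then $\gamma+\chi_1=\sigma+\chi_2$. Every closed edge on the left side belongs to $\cB(\gamma)$, and no edge on the right side does. So this chain is open. It lies in $S(\gamma)$ and has boundary $x+y$, so it contains an open path from $x$ to $y$. Taking $\gamma$ to be a geodesic gives the first bound in \eqref{eq:chemical}.

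For the second bound, suppose that the graph ball of radius $m$ about $w$ misses $Y$. The union $S$ of the clusters meeting this ball is finite and connected, and all its boundary edges are closed. Hence $\iota|S|\leq c(S)\leq\eps|S|+X(w)$, and $m\leq|S|\leq2X(w)/\iota$.
\end{proof}

\subsection{Core geometric estimate: sublinear detours}

The error $X(x)$ in \eqref{eq:chemical} is too large for a Morse lemma. It grows linearly along some paths, and $K$ may be much larger than $1/\eps$. It cannot be improved in general, because of dead ends. However, it can be improved for vertices from which the cluster grows quickly. Call $x\in Y$ \emph{$M$-fat} if $|B_Y(x,m)|\geq e^{m/M}/M$ for all $m\geq0$.

\begin{lemma}\label{lem:detour}
Almost surely, for all $M\geq1$ and all $M$-fat vertices $x,y\in Y$,
\[
 d_Y(x,y)\leq C_M\big(\dH(x,y)+\log N\big)\sqrt N,\qquad\text{where }N=2+X(x).
\]
\end{lemma}

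\begin{proof}
\emph{The core.} Let $\core$ maximize $c(S)-2\eps|S|$ over finite connected sets $S\ni x$. This quantity is at most $X(x)-\eps|S|$, and it is at least $-2\eps$ for $S=\{x\}$. So a maximizer exists, and $|\core|\leq CN$. Maximality has two consequences.
\begin{enumerate}
\item[(i)] Every closed edge within graph distance $g+2$ of $\core$ is incident to $\core$. Otherwise, adding a path to that edge would gain at least $1-2\eps(g+2)>0$.
\item[(ii)] If $S$ is finite and connected and $d_G(S,\core)\geq2$, then
\[
 c(S)\leq2\eps(|S|+d_G(S,\core)).
\]
Otherwise, adding $S$ and a shortest path to it would be a gain.
\end{enumerate}

Suppose that a self-avoiding path $\gamma$ joins $x_1,y_1\in Y$ and has graph distance more than $g+2$ from $\core$. By (i) and induction along chains, so does every edge of $\cB(\gamma)$. Hence $d_G(S(\gamma),\core)\geq2$. Combining (ii) with \eqref{eq:size} and $2\eps\kappa\leq1/2$ gives
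\begin{equation}\label{eq:outside}
 d_Y(x_1,y_1)\leq|S(\gamma)|\leq2|\gamma|+d_G(x_1,x).
\end{equation}
Fix a constant $\rho$ so large that any path in $\Hy$ between two vertices that avoids the open balls $B(w,\rho)$, $w\in\core$, can be replaced by such a path $\gamma$, with $|\gamma|$ at most $C$ times one plus its length. We call these balls \emph{obstacles}.

\medskip\noindent\emph{Leaving the core.}
Let $R=\log N+C_2$, with $C_2$ a large constant. At most $CN^{n+1}$ vertices lie within hyperbolic distance $R$ of $\core$. By fatness, there are $x_1,y_1\in Y$ at hyperbolic distance more than $R$ from $\core$, with
\begin{equation}\label{eq:leave}
 d_Y(x,x_1)+d_Y(y,y_1)\leq C_M\log N .
\end{equation}
We may assume that $x_1\neq y_1$.

\medskip\noindent\emph{A random half-plane.}
Let $\lambda$ be the geodesic line through $x_1$ and $y_1$. The totally geodesic half-planes bounded by $\lambda$ are indexed by the sphere $S^{d-2}$. Choose one of them, $P$, uniformly at random. If an obstacle has a point at distance at least $s$ from $\lambda$, then it subtends an angle at most $Ce^{-s}$ around $\lambda$. Since $d\geq3$, it meets $P$ with probability at most $Ce^{-s}$.

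Consider the two rays in $P$ perpendicular to $\lambda$ at $x_1$ and at $y_1$. An obstacle can meet these rays only at distance at least $R-\rho$ from $\lambda$. So the probability that some obstacle meets them is at most $CNe^{-R}$, which is less than $1/4$ for large $C_2$.

Put $r=\frac12\log N$. Let $\Omega\subset P$ be the closed region between the two rays and at distance at least $r$ from $\lambda$. The expected number of obstacles meeting $\Omega$ is at most $CNe^{-r}=C\sqrt N$. We can therefore fix $P$ so that no obstacle meets the rays and at most $C\sqrt N$ obstacles meet $\Omega$. Running this argument with $\rho+1$ in place of $\rho$ leaves room to enlarge the obstacles slightly. So we may assume that their boundaries cut $P$ in circles in general position with respect to each other and to $\partial\Omega$.

The boundary of $\Omega$ consists of two infinite sides, contained in the rays, and a base of length $\dH(x_1,y_1)\cosh r$. Remove the obstacles from $\Omega$. What is left is a surface with piecewise smooth boundary, and outside a compact set this boundary consists of the two sides only. A noncompact boundary component has two ends, so the two sides belong to the same component.

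This component contains a path between the two corners of $\Omega$ that avoids the obstacles and is made of pieces of the base and arcs of the circles. Each circle has length at most $C$. Adding the two segments of length $r$ from the corners to $x_1$ and $y_1$, we obtain a path from $x_1$ to $y_1$ that avoids all obstacles and has length at most
\[
 2r+\dH(x_1,y_1)\cosh r+C\sqrt N .
\]
The lemma now follows from \eqref{eq:outside} and \eqref{eq:leave}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:center}}\label{sec:center}

We use Proposition~\ref{prop:boundary}, whose proof does not depend on this subsection.

Let $(y_s)$ be the sequence \eqref{eq:legs} between two feet $\eta$ and $\tilde\eta$, and put $\alpha(s)=f(y_s)$. Then $\alpha$ converges to $\varphi(\eta)$ in one direction and to $\varphi(\tilde\eta)$ in the other. We claim that these limits are distinct, and that the geodesic between them passes within distance $r_0$ of $\alpha(0)$, where
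\[
 r_0=\begin{cases}
 C_K&\text{in the subset setting,}\\
 C_KN_0^{3/5},\quad N_0=2+X'(\alpha(0)),&\text{in the cluster setting.}
 \end{cases}
\]
In the subset setting, $\alpha$ is a quasi-geodesic in $\Hy$, and the claim is the Morse lemma.

In the cluster setting, \eqref{eq:legs} shows that
\[
 \dH(\alpha(s),\alpha(s+1))\leq C_3,\qquad d_{Y'}(\alpha(s),\alpha(s'))\geq|s-s'|/C_K-C_K,
\]
where $C_3$ depends on $K$. The map $f$ is $2K$-Lipschitz and at most $C_K$-to-one. So \eqref{eq:legs} also shows that every $\alpha(s)$ is $C_K$-fat.

Fix $m\geq1$, let $\beta$ be the geodesic segment from $\alpha(-m)$ to $\alpha(m)$, and put
\[
 \psi(s)=2\log(N_0+|s|)+C_3 .
\]
Let $s_-\leq0\leq s_+$ be the integers closest to $0$ for which $\dH(\alpha(s),\beta)\leq\psi(s)$, and put $u=s_+-s_-$.

For $s_-<s<s_+$, the segment from $\alpha(s)$ to $\alpha(s+1)$ stays at distance at least $2\log(N_0+|s|)$ from $\beta$. At distance $h$ from $\beta$, the nearest point projection to $\beta$ contracts lengths by a factor of at least $\cosh h$. Hence the projections of $\alpha(s_-)$ and $\alpha(s_+)$ are at distance at most
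\[
 C_3+\sum_{s\in\Z}2C_3(N_0+|s|)^{-2}\leq C_K .
\]
It follows that $\dH(\alpha(s_-),\alpha(s_+))\leq C_K\log(N_0+u)$. By \eqref{eq:lip}, we also have $2+X'(\alpha(s_-))\leq C_K(N_0+u)$. Lemma~\ref{lem:detour} now gives
\[
 u/C_K-C_K\leq d_{Y'}(\alpha(s_-),\alpha(s_+))\leq C_K\sqrt{N_0+u}\,\log(N_0+u).
\]
Thus $u\leq C_KN_0^{3/5}$, and
\[
 \dH(\alpha(0),\beta)\leq C_3u+\psi(s_-)\leq C_KN_0^{3/5}.
\]
This bound is uniform in $m$. Letting $m\to\infty$ proves the claim.

A point within distance $r$ of all three sides of an ideal triangle is within distance $3r+1$ of its center. Indeed, for the triangle $(-\mathbf e,\mathbf e,\infty)$, such a point $(x,t)$ satisfies $|x\pm\mathbf e|\leq t\sinh r$ and $t\leq e^r$. Hence $|x|\leq t\sinh r$ and $e^{-r}\leq t\leq e^r$.

Applying the claim to all three pairs of feet, we see that $D=\dH(f(y_0),\mathsf m)$ is at most $3r_0+1$. This completes the proof in the subset setting. In the cluster setting, \eqref{eq:lip} gives
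\[
 D\leq C_K(1+X'(\mathsf m)+D)^{3/5},
\]
and therefore $D\leq C_K(1+X'(\mathsf m))^{3/5}$.\qed

\section{The boundary map}\label{sec:boundary}

It remains to prove Proposition~\ref{prop:boundary}. Let $f$ be a $K$-quasi-isometric embedding. In this section, $C_f$ and $c_f$ denote positive constants that may depend on $f$ and on the configurations. All exceptional events will depend only on the configurations and on the integer $K$.

\subsection{Preliminaries}

In both settings, $f$ is at most $C_K$-to-one, and
\begin{equation}\label{eq:radial}
 c_f|w|-C_f\leq|f(w)|\leq C_f(1+|w|)\qquad(w\in Y).
\end{equation}
In the cluster setting, this follows from \eqref{eq:chemical}, applied at a fixed vertex of $Y$ and at its image.

Let $\mathbf u$ be an isometry from $\Hy$ to the Poincar\'e ball with $\mathbf u(o)=0$. Integrating the metric along a geodesic gives
\begin{equation}\label{eq:ball}
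 |\mathbf u(y)-\mathbf u(y')|\leq2e^{\dH(y,y')}e^{-|y|}.
\end{equation}
Let $\pi(z)$ be the point of $Y$ nearest to $z\in\Hy$, and define $U(z)=\mathbf u(f(\pi(z)))$. We define a radius $r(z)\geq1$ and a weight $W(z)\geq1$ by
\begin{align*}
 r(z)&=C_0(1+X(z)),& W(z)&=r(z)&&\text{in the cluster setting,}\\
 r(z)&=1+\dH(z,Y),& W(z)&=e^{2Kr(z)}&&\text{in the subset setting.}
\end{align*}
Finally, put
\[
 H(z)=\max\{e^{-|f(w)|}:w\in Y\cap B(z,r(z))\}.
\]
If $C_0$ is large enough in terms of $G$, then
\begin{equation}\label{eq:step}
 |U(z)-U(z')|\leq C_KW(z)H(z)\qquad\text{whenever }\dH(z,z')\leq1 .
\end{equation}
In the cluster setting, \eqref{eq:lip} and \eqref{eq:chemical} show that $\pi(z)$ and $\pi(z')$ are joined by an open path in $B(z,r(z))$ with at most $r(z)$ edges. We apply \eqref{eq:ball} to the images of consecutive vertices of this path. In the subset setting, $\dH(\pi(z),\pi(z'))\leq2r(z)$, and we apply \eqref{eq:ball} once.

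In the subset setting, $r(z)$ has a doubly exponential tail. In the cluster setting, it has an exponential tail by \eqref{eq:tail}, with a rate that we can make as large as we like by increasing $p_0$. So in both settings, for every $K$,
\begin{equation}\label{eq:moment}
 \sup_{z\in\Hy}\Exp\big[e^{12r(z)}W(z)^6\big]<\infty .
\end{equation}
Also, by the Borel--Cantelli lemma over $V$, almost surely
\begin{equation}\label{eq:growth}
 \sup_{z\in\Hy}\big(r(z)-\theta|z|\big)<\infty .
\end{equation}
This holds with $\theta=1/2$ in the cluster setting, and with every $\theta>0$ in the subset setting.

\subsection{Proof of Proposition~\ref{prop:boundary}}

\emph{Continuity.}
By \eqref{eq:radial} and \eqref{eq:growth}, we have $W(z)H(z)\leq C_fe^{-c_f|z|}$. Suppose that the segment from $z$ to $z'$ is at distance $m$ from $o$. Its point at arclength $s$ from the point nearest to $o$ is at distance at least $(m+s)/2$ from $o$. Summing \eqref{eq:step} along the segment gives
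\[
 |U(z)-U(z')|\leq C_fe^{-c_fm}.
\]
When $z$ and $z'$ tend to the same boundary point, $m$ tends to infinity. Hence $U$ has a limit $\varphi(\xi)$ at each $\xi\in\partial\Hy$, the map $\varphi$ is continuous, and $U(x,t)\to\varphi(x)$ locally uniformly as $t\to0$. By \eqref{eq:radial} and \eqref{eq:growth}, $\varphi$ takes values in the unit sphere. Since $\pi$ is the identity on $Y$, the map $\varphi$ extends $f$.

\medskip\noindent\emph{An energy bound.}
Fix a cube $Q=[-q,q]^n$ with $q$ an integer, and let $Z_N=Q\times[e^{-2N},e^{-N}]$. Since $n\geq2$, we have
\[
 (AB)^{3/2}\leq A^n+B^6\qquad\text{for }A\geq0,\ B\geq1 .
\]
To see this, treat the cases $A\geq B^3$ and $A<B^3$ separately. We apply it at $z=(x,t)$ with $A=e^{-2r}H/t$ and $B=e^{2r}W$. The hyperbolic volume element is $d\!\operatorname{vol}=t^{-n-1}\,dx\,dt$, so
\begin{equation}\label{eq:young}
 \int_{Z_N}\Big(\frac{WH}{t}\Big)^{3/2}\frac{dx\,dt}{t}
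 \leq\int_{Z_N}e^{-2nr}H^n\,d\!\operatorname{vol}+\int_{Z_N}e^{12r}W^6\,\frac{dx\,dt}{t}.
\end{equation}

For $z\in Z_N$, the maximum defining $H(z)$ is attained at some $w\in Y$ with $\dH(z,w)\leq r(z)$. By \eqref{eq:radial} and \eqref{eq:growth}, this point satisfies $|f(w)|\leq C_fN$, where $C_f$ may now depend on $Q$. The integral of $e^{-2n\dH(z,w)}$ over $z\in\Hy$ is a finite constant. Since $f$ is at most $C_K$-to-one, the first term on the right of \eqref{eq:young} is at most
\[
 C\sum_{w\in Y:\,|f(w)|\leq C_fN}e^{-n|f(w)|}
 \leq C_K\sum_{y\in V:\,|y|\leq C_fN}e^{-n|y|}\leq C_fN .
\]

The second term depends on $f$ only through $K$. By \eqref{eq:moment}, its expectation is $O(N)$. By Fatou's lemma, almost surely it is $O(N)$ along a subsequence.

The interval $[e^{-2N},e^{-N}]$ has measure $N$ under $dt/t$. We conclude that there are heights $t_i\to0$ for which $\int_Q(WH/t_i)^{3/2}\,dx\leq C_f$, the integrand being evaluated at $(x,t_i)$. The points $(x,t)$ and $(x+t\mathbf e,t)$ are at distance at most $1$, so \eqref{eq:step} gives
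\begin{equation}\label{eq:energy}
 \big\|U(\cdot+t_i\mathbf e,t_i)-U(\cdot,t_i)\big\|_{L^{3/2}(Q)}\leq C_ft_i .
\end{equation}

\medskip\noindent\emph{Absolute continuity.}
Let $Q'=[-q+1,q-1]^n$ and $0<s<1$. Add up $\lfloor s/t_i\rfloor$ translates of \eqref{eq:energy}, and let $i\to\infty$. By locally uniform convergence,
\[
 \|\varphi(\cdot+s\mathbf e)-\varphi\|_{L^{3/2}(Q')}\leq C_fs .
\]
The difference quotients are thus bounded in the reflexive space $L^{3/2}(Q')$. As $q$ is arbitrary, $\varphi$ has a weak derivative in the direction $\mathbf e$ that lies in $L^{3/2}_{\mathrm{loc}}(\R^n)$. A continuous function with this property is locally absolutely continuous on almost every line parallel to $\mathbf e$.\qed

\end{document}
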